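\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{rvconjecture}{RV Conjecture}
\newtheorem*{BasicIneq}{Basic Inequality}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\LOG}{\mathrm{LOG}}
\newcommand{\AL}{{\mathcal{A}_L}}
\newcommand{\OLU}{{\mathcal{O}_L^*}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Rodriguez Villegas conjecture]{The Rodriguez Villegas conjecture\\ for all higher exterior powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

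\begin{abstract}
Rodriguez Villegas conjectured that every non-zero element of the $j$-th exterior power of the unit lattice of a number field has $1$-norm at least $c_0c_1^j$, with absolute constants $c_0>0$ and $c_1>1$. Chinburg, Friedman and Sundstrom verified this for the pure wedges attached to certain subgroups of very small co-rank. We prove it, with $c_1=1.1$, for every number field, every $j\ge2$ and every element, pure or not. The conjecture is therefore equivalent to its case $j=1$, which is Lehmer's conjecture. The main step is to show that non-zero vectors in the $j$-th exterior power of a semistable lattice of co-volume $1$ have length at least $(2/\pi)^{j/2}$.
\end{abstract}
\maketitle

\section{Introduction}
In 2002 Rodriguez Villegas proposed a lower bound covering all the exterior powers of the unit lattice of a number field. Its first case is Lehmer's conjecture, and its last is Zimmert's exponential lower bound for the regulator \cite{Zi}. In the strong form recorded in \cite{CFS} it reads as follows.

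\begin{rvconjecture}
For some absolute constants $c_0>0$ and $c_1>1$, the inequality
\begin{equation}\label{RV}
\|\omega\|_1\ge c_0c_1^j\qquad\qquad\big(0\ne\omega\in\bw^j\LOG(\OLU)\big)
\end{equation}
holds for all number fields $L$ and all $j\ge1$.
\end{rvconjecture}

\noindent The map $\LOG\colon\OLU\to\R^\AL$ is given by $\LOG(u)_v:=e_v\log|u|_v$, where $\AL$ is the set of archimedean places of $L$ and $e_v:=[L_v:\R]$. The norms $\|\ \|_1$ and $\|\ \|_2$ on $\bw^j\R^\AL$ refer to the basis of wedge products of the standard basis vectors $\delta^v$. Throughout, $n:=[L:\Q]$ and $r_L:=|\AL|-1$.

Most earlier work concerns pure wedges $\omega=\LOG(u_1)\wedge\cdots\wedge\LOG(u_j)$, that is, subgroups of $\OLU$. For these, \eqref{RV} follows from work of Pohst \cite{Po} when $L$ is totally real. Amoroso and David \cite{AD1} bounded $\|\omega\|_2$ below in terms of $j$ for each $j\ge3$, and obtained further cases in \cite{AD2} from height bounds and the geometry of numbers; see also \cite{AV}. Friedman and Skoruppa \cite{FS} treated the relative units of an extension $L/K$ of large degree. Chinburg, Friedman and Sundstrom \cite{CFS} then proved that $\|\omega\|_2\ge1.1^j$ for every subgroup containing these relative units, provided that $[L:K]\ge N_0\cdot2.01^{[K:\Q]}$. For arbitrary $\omega$, Kim and Song \cite{KS} settled the case in which $j=2$ and $L$ is a real multi-quadratic field.

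Here we remove from the theorem of \cite{CFS} the subfield, the assumption of high rank, and the restriction to pure wedges.

\begin{maintheorem}
There is an absolute constant $n_0$ with the following property. If $[L:\Q]\ge n_0$, $j\ge2$ and $0\ne\omega\in\bw^j\LOG(\OLU)$, then
\begin{equation}\label{Main1}
\|\omega\|_1\ge1.1^j.
\end{equation}
If moreover $j\ge\frac25r_L$, then
\begin{equation}\label{Main2}
\|\omega\|_2\ge1.1^j.
\end{equation}
For fields of smaller degree these inequalities hold up to an absolute factor $c_0>0$. Thus \eqref{RV} holds with $c_1=1.1$ for all $L$ and all $j\ge2$.
\end{maintheorem}

\noindent Hence the RV conjecture is equivalent to Lehmer's conjecture, about which we prove nothing new.

We pass from pure wedges to arbitrary ones by a theorem on Euclidean lattices. Let $\mu(W):=-\log\mathrm{covol}(W)/\rk W$. The slopes of a lattice are recalled in \S\ref{Slopes}; they are determined by the co-volumes of its sublattices.

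\begin{theorem}\label{LatticeThm}
Let $\Lambda$ be a Euclidean lattice with slopes $\mu_1\ge\mu_2\ge\cdots$. Every non-zero sublattice $W\subset\bw^j\Lambda$ satisfies
\[
\mu(W)\le\mu_1+\cdots+\mu_j+\tfrac j2\log\tfrac\pi2+\tfrac14\log\rk W.
\]
In particular, if all sublattices of $\Lambda$ have co-volume at least $1$, then all non-zero elements of $\bw^j\Lambda$ have length at least $(2/\pi)^{j/2}$.
\end{theorem}

The proof uses the recent theorem of Chen and Yuan \cite{CY}, conjectured by Bost, that tensor products of semistable lattices are semistable. Applied to the usual embedding $\bw^j\Lambda\to\Lambda^{\otimes j}$ \cite[\S7]{GR}, their theorem gives the lower bound $(j!)^{-1/2}$, which is too weak for \eqref{RV}. We recover the factorial from divided powers.

In \S\ref{Basic} we prove an inequality for a nilpotent endomorphism $D$ of a lattice such that every $D^m/m!$ is integral. A module over an exterior algebra supplies such a $D$, and in \S\ref{Modules} we apply the inequality at a critical point in the space of norms. This gives a differential inequality, which we integrate in \S\ref{Exterior} to prove Theorem \ref{LatticeThm}. Units first appear in \S\ref{Theta}, where we bound the co-volumes of all their subgroups by positive definite functions. In \S\ref{Proof} we choose a Euclidean norm adapted to the $1$-norm and deduce the Main Theorem.

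\section{Slopes}\label{Slopes}
A \emph{lattice} is a free $\Z$-module $X$ of finite rank with a Euclidean norm $|\ |$ on $X_\R$. We put $\deg X:=-\log\mathrm{covol}(X)$, so that $\mu(X)=\deg X/\rk X$. Sublattices, quotients by saturated sublattices, tensor products and exterior powers carry their usual norms. The degree is additive in exact sequences, and only finitely many sublattices of $X$ have degree above a given bound. We write $\Pi_W$ for the orthogonal projection onto $W_\R$, and $\|A\|^2:=\tr(A^*A)$ for an operator $A$.

For $T$ self-adjoint, let $X(T)$ be $X$ with the norm $x\mapsto|\e^{-T}x|$. Every Euclidean norm arises in this way. In passing from $X$ to $X(T)$, the degree of a sublattice $W$ increases by $\tr(T\Pi_W)+O(\|T\|^2)$.

The lattice $X$ is \emph{semistable} if $\mu(W)\le\mu(X)$ for all non-zero $W\subset X$. In general there is a unique filtration $0=F_0\subset\cdots\subset F_m=X$ by saturated sublattices such that the $F_i/F_{i-1}$ are semistable and $\mu(F_i/F_{i-1})$ is strictly decreasing \cite{St}, \cite{Gr}. We call it the canonical filtration. Let $H_X$ be the self-adjoint operator acting by $\mu(F_i/F_{i-1})$ on the orthogonal complement of $F_{i-1,\R}$ in $F_{i,\R}$. Its eigenvalues $\mu_1\ge\mu_2\ge\cdots$ are the \emph{slopes} of $X$. The function $k\mapsto\mu_1+\cdots+\mu_k$ is the least concave function lying above all the points $(\rk W,\deg W)$. In particular, the slopes depend continuously on the norm. Note that $X(-H_X)$ is semistable of degree $0$.

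By \cite[Theorem 1.2]{CY}, the tensor product of two semistable lattices is semistable. Applying this to the quotients of the canonical filtrations gives
\begin{equation}\label{Tensor}
H_{X\otimes X'}=H_X\otimes1+1\otimes H_{X'}.
\end{equation}

\begin{lemma}\label{HN}
Let $X$ be a lattice.

\noindent\textup{(a)} Every sublattice $W$ satisfies $\deg W\le\tr(H_X\Pi_W)$.

\noindent\textup{(b)} If $X_1,\ldots,X_m$ are the successive quotients of any filtration by saturated sublattices, then $\|H_X\|^2\le\sum_i\|H_{X_i}\|^2$.

\noindent\textup{(c)} If $\psi$ is convex and continuously differentiable, then as $T\to0$,
\[
\tr\psi(H_{X(T)})\ge\tr\psi(H_X)+\tr\big(T\psi'(H_X)\big)+o(\|T\|).
\]
\end{lemma}
\begin{proof}
Let $k_i:=\rk(W\cap F_i)$. Then $\deg W\le\sum_i(k_i-k_{i-1})\mu(F_i/F_{i-1})$. Also $k_i\le\tr(\Pi_W\Pi_{F_i})$, with equality when $F_i=X$. Summation by parts gives (a).

In (b), intersecting $W$ with the filtration shows that $\deg W$ is at most the sum of the $\rk W$ largest among the slopes of all the $X_i$. Equality holds for $W=X$. So these slopes majorize those of $X$, and (b) follows by convexity.

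For (c), compute the numbers $\mu(F_i/F_{i-1})$ in $X(T)$ and count each with multiplicity $\rk(F_i/F_{i-1})$. For small $T$ they are decreasing, and so are majorized by the slopes of $X(T)$. The sum of their images under $\psi$ has the expansion on the right-hand side.
\end{proof}

\section{The basic inequality}\label{Basic}
Call an endomorphism $D$ of a lattice $X$ \emph{admissible} if it is nilpotent and $D^mX\subset m!X$ for all $m$. This property passes to saturated $D$-stable sublattices and to their quotients. Our aim in this section is the following.

\begin{BasicIneq}
If $D$ is admissible, then
\begin{equation}\label{MainIneq}
\tr\big(H_X[D^*,D]\big)\le\frac1{2\sqrt\e}\,\|D\|\,\big\|[D^*,D]\big\|.
\end{equation}
\end{BasicIneq}

We treat $(X,D)$ as an analogue of a Higgs bundle \cite{Si}, and begin with the equation that will hold at an extremum.

\begin{lemma}\label{Critical}
If $D\ne0$ is admissible and $H_X=c\,[D^*,D]$ with $c>0$, then $c\le1/(4\e)$.
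\end{lemma}
\begin{proof}
Give the successive vectors of a Jordan chain of $D$ of length $l+1$ the weights $l,l-2,\ldots,-l$. Let $X_{\le i}$ be the saturated sublattice spanned over $\Q$ by the vectors of weight at most $i$ in a Jordan basis, and let $G_i:=X_{\le i}/X_{\le i-1}$. We identify the orthogonal sum $G_\R:=\bigoplus_iG_{i,\R}$ isometrically with $X_\R$, and let $h$ act by $i$ on $G_{i,\R}$. As $DX_{\le i}\subset X_{\le i-2}$, we have $\tr(h[D^*,D])\ge2\|D\|^2$. Lemma \ref{HN}(a), applied to each $X_{\le i}$, gives
\begin{equation}\label{Crit1}
\sum_ii\deg G_i\ge\tr(hH_X)\ge2c\|D\|^2.
\end{equation}

Let $\bar D\colon G_i\to G_{i-2}$ be induced by $D$. It is admissible on $\bigoplus_iG_i$, and $\|\bar D\|\le\|D\|$. Rescale each Jordan chain $u_0,\ldots,u_l$ in $G_\R$ so that $\bar Du_{m-1}=\sqrt{m(l+1-m)}\,u_m$. Let $|\ |_0$ be the norm making these vectors orthonormal, and let $\bar D^\dagger$ be the adjoint of $\bar D$ for this norm. Then $[\bar D^\dagger,\bar D]=h$, and we have a representation of $\mathrm{SL}_2(\R)$ in which rotations act isometrically. The identity
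\[
\begin{pmatrix}1&0\\1&1\end{pmatrix}=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}
\]
gives $\exp\bar D=\exp(\bar D^\dagger)\,J\exp(\bar D^\dagger)$, where $J$ is an isometry for $|\ |_0$ taking $G_{i,\R}$ to $G_{-i,\R}$. Since $\bar D^\dagger$ raises weights, the block
\[
\Delta_s\colon\bigoplus_{i\ge s}G_i\longrightarrow\bigoplus_{i\ge s}G_{-i}\qquad\qquad(s\ge1)
\]
of $\exp\bar D$ preserves $|\ |_0$-volume. It is integral, as $\bar D$ is admissible.

Write the given norm on $G_\R$ as $|\e^{-T}u|_0$, where $T$ is self-adjoint and preserves the grading. Comparing the co-volumes of the image and of the target of $\Delta_s$, we find
\[
\sum_{i\ge s}(\deg G_i-\deg G_{-i})\le\sum_{i\ge s}\big(\tr T|_{G_i}-\tr T|_{G_{-i}}\big).
\]
Summing over $s\ge1$ gives $\sum_ii\deg G_i\le\tr(hT)$. Finally, take a $|\ |_0$-orthonormal eigenbasis of $T$, with eigenvalues $T_p$. As $\e^y\ge\e y$,
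\[
\|D\|^2\ge\sum_{p,q}\bar D_{pq}^2\,\e^{2(T_q-T_p)}\ge2\e\tr\big(T[\bar D^\dagger,\bar D]\big)=2\e\tr(hT).
\]
With \eqref{Crit1} this gives $\|D\|^2\ge4\e c\|D\|^2$.
\end{proof}

\begin{lemma}\label{SemistablePair}
Let $D$ be admissible. If $\deg X=0$ and every $D$-stable sublattice has degree at most $0$, then $\|H_X\|^2\le\|D\|^2/(4\e)$.
\end{lemma}
\begin{proof}
Fix $c>1/(4\e)$ and put $\Phi(X,D):=\|H_X\|^2-c\|D\|^2$. Suppose that $\Phi>0$ for some pair satisfying the hypotheses, and let $r$ be the least rank in which this happens.

We claim that $\Phi$ attains a maximum on such pairs of rank $r$. A proper non-zero step $F_i$ of the canonical filtration has positive degree, so $D$ induces a non-zero map $F_i\to X/F_i$. Hence consecutive distinct slopes differ by at most $\log\|D\|$. The condition $\Phi>0$ therefore bounds both $\|D\|$ and the slopes. By Mahler's compactness theorem we may take $X=\Z^r$, with the Gram matrix in a compact set and $D$ in a finite set. The hypotheses are closed conditions, so the claim follows.

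Let $(X,D)$ be a maximizing pair. If a saturated $D$-stable sublattice $0\ne X'\ne X$ had degree $0$, then $X'$ and $X/X'$ would satisfy the hypotheses, and Lemma \ref{HN}(b) would give $\Phi(X,D)\le0$. So all such $X'$ have negative degree, and $(X(T),D)$ satisfies the hypotheses for all small $T$ of trace $0$. In $X(T)$ the squared norm of $D$ is $\|D\|^2+2\tr(T[D^*,D])+O(\|T\|^2)$. Maximality and Lemma \ref{HN}(c) now force $H_X=c\,[D^*,D]$. As $H_X\ne0$, this contradicts Lemma \ref{Critical}.
\end{proof}

\begin{proof}[Proof of the Basic Inequality]
Construct the canonical filtration using only $D$-stable sublattices. Let $K$ be the resulting analogue of $H_X$. Thus $K$ is a scalar plus a positive combination of projections $\Pi_W$, where $W$ is $D$-stable and $\tr(K\Pi_W)=\deg W$. Lemma \ref{HN}(a) gives $\tr(H_XK)\ge\|K\|^2$. Lemma \ref{SemistablePair} applies to each quotient of the filtration after rescaling it to degree $0$. Hence, by Lemma \ref{HN}(b),
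\[
\|H_X-K\|^2\le\|H_X\|^2-\|K\|^2\le\|D\|^2/(4\e).
\]
For $D$-stable $W$ we have $\tr(\Pi_W[D^*,D])=-\|\Pi_WD(1-\Pi_W)\|^2\le0$. So $\tr(K[D^*,D])\le0$, and \eqref{MainIneq} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Modules over the exterior algebra}\label{Modules}
In this section we fix a lattice $\Lambda$ and a number $z>0$, and put $\beta:=z/(1+z)$. By a \emph{module} we mean a finite orthogonal sum of lattices $M=\bigoplus_kM_k$, together with homomorphisms $a_y\colon M_k\to M_{k-1}$ which are additive in $y\in\Lambda^\vee:=\mathrm{Hom}(\Lambda,\Z)$ and satisfy $a_y^2=0$. Submodules are understood to be graded and saturated. Let $N$ act by $k$ on $M_k$. For operators preserving the grading of $M\ne0$, put
\[
\tau(A)=\tau_M(A):=\frac{\tr(z^NA)}{\tr(z^N)},\qquad\Cov(A,A'):=\tau(AA')-\tau(A)\tau(A'),
\]
and $\Var(A):=\Cov(A,A)$. Note that $\tau(H_M)$ and $\Cov(H_M,N)$ depend only on the ranks and degrees of the $M_k$.

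Let $\{x_i\}$ be an orthonormal basis of $\Lambda_\R$, and let $a_i$ be the operators attached to the dual basis. Define
\[
R:=\sum_ia_i^*a_i,\quad R':=\sum_ia_ia_i^*,\quad\En(M):=(1-\beta)\tau(R),\quad w:=(1-\beta)R-\beta R'.
\]
We shall bound $\Cov(H_M,N)$ by $\En(M)/4$ for a suitable class of modules.

Let $Y$ and $T$ be self-adjoint operators on $\Lambda_\R$ and $M_\R$, with $T$ graded. Take orthonormal eigenbases $\{x_i\}$ of $Y$ and $\{u_p\}$ of $T$ and $N$, with eigenvalues $Y_i$, $T_p$ and $N_p$. Replacing $\Lambda$ by $\Lambda(-Y)$ and $M$ by $M(T)$ changes $\En(M)$ to
\begin{equation}\label{Change}
\sum_{i,p,q}\kappa_{ipq}\,\e^{2(Y_i+T_q-T_p)},\qquad\qquad\kappa_{ipq}:=\frac{(1-\beta)z^{N_q}}{\tr(z^N)}\,(a_i)_{pq}^2.
\end{equation}
Directly from the definitions,
\begin{equation}\label{Moments}
\sum_{i,p,q}\kappa_{ipq}(T_q-T_p)=\tau(Tw),\qquad\qquad\sum_{i,p,q}\kappa_{ipq}=\En(M)=\tau(Nw).
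\end{equation}

\subsection{Existence of the critical points}
We need a special norm on $M$ and a special norm on $\Lambda$. The first is supplied by a case of King's theorem \cite{Ki}. Call $M$ \emph{stable} if $\tau_{M'}(N)<\tau_M(N)$ for all submodules $0\ne M'\ne M$.

\begin{lemma}\label{Balanced}
If $M$ is stable, then the $M_k$ can be given new norms for which $w=2\e\,(N-\tau(N))$.
\end{lemma}
\begin{proof}
Let $\nu$ be the largest value of $\tau_V(N)$ on non-zero submodules $V\subset M_\C$. The sum of all the minimal submodules attaining $\nu$ is a direct sum of some of them, so it attains $\nu$. It is invariant under $\mathrm{Aut}(\C)$, hence rational, hence equal to $M_\C$. Thus $\nu=\tau_M(N)$, and every submodule attaining $\nu$ is a direct summand. The same holds over $\R$, as one sees by taking the real part of a projection. So $M_\R$ is a direct sum of real modules $V$ with $\tau_V(N)=\nu$, each of which is stable with respect to its real submodules. It suffices to treat one such $V$.

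For $T$ graded and self-adjoint on $V$, put
\[
f(T):=\En(V(T))-4\e\,\tau_V\big(T(N-\nu)\big).
\]
By \eqref{Change}, $f(tT)$ is convex in $t$. If $T$ is not scalar, then $f(tT)\to+\infty$ as $t\to+\infty$. This is clear if $\kappa_{ipq}\ne0$ for some $T_q>T_p$. Otherwise each spectral subspace $\{T\ge s\}$ is a submodule, and stability gives $\tau_V(T(N-\nu))<0$. As $f$ is unchanged by adding scalars to $T$, it attains a minimum. Viewed as a function of the norm, $f$ depends on the initial norm only through an additive constant, so we may assume that the minimum is at $T=0$. Then \eqref{Moments} gives $2w=4\e(N-\nu)$.
\end{proof}

Next consider the graded lattice $\bw\Lambda:=\bigoplus_k\bw^k\Lambda$. For an operator $T$ on $\Lambda_\R$, let $\widetilde T$ be its extension to a derivation of $\bw\Lambda_\R$.

\begin{lemma}\label{Background}
Let $\Lambda$ be semistable of degree $0$. For each $\epsilon>0$ there is a self-adjoint $Y$ such that $B:=\bw(\Lambda(Y))$ satisfies
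\begin{equation}\label{LinearPart}
\Cov(H_B,\widetilde T)=(1+\epsilon)\beta(1-\beta)\tr(TY)
\end{equation}
for every self-adjoint operator $T$ on $\Lambda(Y)$. Moreover, $\epsilon\|Y\|\to0$ as $\epsilon\to0$.
\end{lemma}
\begin{proof}
For arbitrary $Y$, let $\Lambda_1,\ldots,\Lambda_m$ be the quotients of the canonical filtration of $\Lambda(Y)$. Each graded piece of $B$ has a filtration with quotients $\bigotimes_l\bw^{k_l}\Lambda_l$. The slopes of this quotient have mean $\sum_lk_l\mu(\Lambda_l)$. They differ from their mean by a bounded amount, since semistable lattices of given rank form a compact set up to scaling. Under $\tau$ the $k_l$ are independent binomial variables with parameters $\rk\Lambda_l$ and $\beta$. So Lemma \ref{HN}(b) gives
\[
\Var(H_B)\le\beta(1-\beta)\|H_{\Lambda(Y)}\|^2+C\le\beta(1-\beta)\|Y\|^2+C,
\]
with $C$ depending only on $\rk\Lambda$. The second inequality holds because the slopes of $\Lambda$ vanish, so that those of $\Lambda(Y)$ are majorized by the eigenvalues of $Y$.

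It follows that $\Var(H_B)-(1+\epsilon)\beta(1-\beta)\|Y\|^2$ attains a maximum. Its value at $Y=0$ is non-negative, so $\epsilon\beta(1-\beta)\|Y\|^2\le C$ at the maximum. Now replace $\Lambda(Y)$ by $\Lambda(Y)(T)$. Then $\e^{2Y}$ is replaced by a conjugate of $\e^T\e^{2Y}\e^T$, so $\|Y\|^2$ increases by $2\tr(TY)+o(\|T\|)$. By Lemma \ref{HN}(c), $\Var(H_B)$ increases by at least $2\Cov(H_B,\widetilde T)+o(\|T\|)$. Using both $T$ and $-T$ gives \eqref{LinearPart}.
\end{proof}

\subsection{Inequalities at the critical points}
The next identity is the anticommuting form of a familiar one for commuting matrices.

\begin{lemma}\label{Curvature}
Put $\Gamma_{il}:=a_i^*a_l+a_la_i^*$. Then $\beta(1-\beta)\sum_{i,l}\tau(\Gamma_{il}^*\Gamma_{il})=\tau(w^2)$.
\end{lemma}
\begin{proof}
If $A$ raises the grading by $1$, then $\tau(Aa_i)=z\,\tau(a_iA)$. Hence
\[
\sum_{i,l}\tau(a_l^*a_ia_i^*a_l)=z\,\tau(R'^2),\qquad\qquad\sum_{i,l}\tau(a_ia_l^*a_la_i^*)=z^{-1}\tau(R^2).
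\]
Since the $a_i$ anticommute, the two remaining terms are
\[
\sum_{i,l}\tau(a_l^*a_ia_la_i^*)=-\tau(RR'),\qquad\qquad\sum_{i,l}\tau(a_ia_l^*a_i^*a_l)=-\tau(R'R).
\]
Add these four expressions and multiply by $\beta(1-\beta)$.
\end{proof}

\begin{lemma}\label{StableCase}
If $\Lambda$ is semistable of degree $0$ and $M$ is stable, then
\begin{equation}\label{CovBound}
\Cov(H_M,N)\le\tfrac14\En(M).
\end{equation}
\end{lemma}
\begin{proof}
Take $\epsilon$, $Y$ and $B$ as in Lemma \ref{Background}. Regard $M$ as a module for $\Lambda(Y)$, and let $M^\circ$ be $M$ with the norm given by Lemma \ref{Balanced}. In this proof $a_i$, $w$, $\kappa_{ipq}$ and $\En^\circ:=\En(M^\circ)$ refer to the norms of $\Lambda(Y)$ and $M^\circ$, and the $x_i$ are eigenvectors of $Y$. By \eqref{Moments},
\[
\En^\circ=2\e\Var(N),\qquad\qquad\tau(w^2)=2\e\,\En^\circ.
\]

Let $b_i$ be exterior multiplication by $x_i$ on $B_\R$, and let $D:=\sum_ia_i\otimes b_i$. This operator can be computed with any pair of dual bases of $\Lambda_\R^\vee$ and $\Lambda_\R$. Using $\Z$-bases, we see that it is a sum of commuting endomorphisms of $M^\circ\otimes B$ of square $0$. So $D$ is admissible. It also preserves the total grading.

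Put $c_{il}:=b_lb_i^*$ for $i\ne l$, and $c_{ii}:=b_ib_i^*-\beta$. The anticommutation relations between the $b_l$ and the $b_i^*$ give
\begin{equation}\label{Commutator}
[D^*,D]=w\otimes1-\sum_{i,l}\Gamma_{il}\otimes c_{il}.
\end{equation}
For the inner product $\tau_B(A^*A')$, the $c_{il}$ are orthogonal to $1$ and to one another, and each has squared length $\beta(1-\beta)$. With $\tau:=\tau_M\otimes\tau_B$, Lemma \ref{Curvature} therefore gives
\[
\tau\big([D^*,D]^2\big)=2\tau(w^2)=4\e\,\En^\circ,\qquad\text{while}\qquad\tau(D^*D)=\En^\circ.
\]
Apply the Basic Inequality to the piece of $M^\circ\otimes B$ of total grading $s$, multiply by $z^s$ and sum over $s$. The Cauchy--Schwarz inequality yields
\[
\tau\big(H_{M^\circ\otimes B}[D^*,D]\big)\le\En^\circ.
\]

We evaluate the left-hand side by \eqref{Tensor} and \eqref{Commutator}. The term $H_{M^\circ}\otimes1$ contributes $\tau(H_{M^\circ}w)$. For $1\otimes H_B$ we apply \eqref{LinearPart} to the symmetric matrix with entries $\tau(\Gamma_{il})=\tau(a_i^*a_l)/\beta$, and obtain $-(1+\epsilon)\sum\kappa_{ipq}Y_i$. Thus
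\begin{equation}\label{AtCritical}
\tau(H_{M^\circ}w)\le\sum\kappa_{ipq}Y_i+\En^\circ+\epsilon\|Y\|\En^\circ.
\end{equation}

We now return to the original norms, writing $M=M^\circ(T)$. As $w=2\e(N-\tau(N))$, we have $\tau(H_{M^\circ}w)+\tau(Tw)=2\e\Cov(H_M,N)$. Using $\e^{2y}\ge\frac2\e(y+1)$ in \eqref{Change}, and then \eqref{Moments} and \eqref{AtCritical}, we find
\[
\En(M)\ge\frac2\e\Big(\sum\kappa_{ipq}Y_i+\tau(Tw)+\En^\circ\Big)\ge4\Cov(H_M,N)-4\epsilon\|Y\|\Var(N).
\]
Let $\epsilon\to0$.
\end{proof}

\begin{corollary}\label{ModuleBound}
Let $\Lambda$ be semistable of degree $0$. Then \eqref{CovBound} holds for every module $M$ such that $\tau_{M'}(H_{M'})\le\tau_M(H_M)$ for all non-zero submodules $M'$.
\end{corollary}
\begin{proof}
Choose a submodule with the largest value of $\tau(N)$, and of least rank subject to this. Pass to the quotient and repeat. This gives a filtration with stable quotients $M^{(1)},\ldots,M^{(m)}$, for which the numbers $\nu_l:=\tau_{M^{(l)}}(N)$ are non-increasing. Let $p_l$ be the fraction of $\tr(z^N)$ contributed by $M^{(l)}$, and let $h_l:=\tau_{M^{(l)}}(H_{M^{(l)}})-\tau_M(H_M)$. Since degrees are additive,
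\[
\Cov(H_M,N)=\sum_lp_l\Cov(H_{M^{(l)}},N)+\sum_lp_lh_l\nu_l.
\]
By Lemma \ref{StableCase}, the first sum is at most $\frac14\sum_lp_l\En(M^{(l)})\le\frac14\En(M)$. By hypothesis, the partial sums of $\sum_lp_lh_l$ are non-positive, and the total is $0$. Summation by parts shows that the second sum is non-positive.
\end{proof}

\section{Exterior powers of a lattice}\label{Exterior}
We now prove Theorem \ref{LatticeThm}. Passing from $\Lambda$ to $\Lambda(-H_\Lambda)$ multiplies lengths in $\bw^j\Lambda$ by at most $\e^{\mu_1+\cdots+\mu_j}$. So we may assume that $\Lambda$ is semistable of degree $0$.

Make $\bw\Lambda$ a module by letting $a_y$ be contraction with $y$. On any non-zero submodule $M$ we have $R=N$ and $M_0=\Z$. We now let $z$ vary, and define
\[
\ell(z):=\frac12\log\frac{\arctan\sqrt z}{\sqrt z},\qquad G_M(z):=\tau_M\big(H_M-\ell(z)N\big)-\frac14\log\tr_M(z^N).
\]
The function $\ell$ is chosen so that
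\begin{equation}\label{ODE}
z\ell'(z)+\frac14=\frac{\e^{-2\ell(z)}}{4(1+z)},\qquad\qquad\lim_{z\to0}\ell(z)=0.
\end{equation}
Let $G(z)$ be the supremum of $G_M(z)$ over all non-zero submodules $M\subset\bw\Lambda$. Taking $M=\Z$ shows that $G\ge0$. If $G_M(z)\ge-1$ for some $z$ in a given compact interval, then every $\deg M_k$ is bounded below, which leaves finitely many $M$. So $G$ is locally the maximum of finitely many smooth functions.

Suppose that $G_M(z)=G(z)$. Since $\tr(z^N)$ decreases on passing to a submodule, the rescaled module $M(-\ell(z)N)$ satisfies the hypothesis of Corollary \ref{ModuleBound}. Hence
\[
\Cov\big(H_M-\ell(z)N,N\big)\le\frac{\e^{-2\ell(z)}}{4(1+z)}\,\tau_M(N),
\]
and \eqref{ODE} gives
\[
zG_M'(z)=\Cov\big(H_M-\ell(z)N,N\big)-\big(z\ell'(z)+\tfrac14\big)\tau_M(N)\le0.
\]
Thus $G$ is non-increasing. As $M_0=\Z$ and the degrees of the $M_k$ are bounded above, $\limsup_{z\to0}G(z)\le0$. Therefore $G_M(z)\le0$ for all $M$ and all $z$.

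Let $M$ be the smallest submodule containing $W\subset\bw^j\Lambda$. Its top piece $M_j$ is the saturation of $W$. As $z\to\infty$ we have $\ell(z)+\frac14\log z\to\frac12\log\frac\pi2$, so
\[
0\ge\lim_{z\to\infty}G_M(z)=\mu(M_j)-\tfrac j2\log\tfrac\pi2-\tfrac14\log\rk W.
\]
Since $\mu(W)\le\mu(M_j)$, Theorem \ref{LatticeThm} is proved. \qed

\medskip
We shall also need a small gain when $\omega$ involves many directions.

\begin{corollary}\label{FullSupport}
Let $\Lambda$ be semistable of degree $0$ and rank $r$. Suppose that $0\ne\omega\in\bw^j\Lambda$ lies in $\bw^j\Lambda'$ for no saturated sublattice $\Lambda'\ne\Lambda$. Then $|\omega|^2\ge j^{-1}\sqrt r\,(2/\pi)^{j-1}$.
\end{corollary}
\begin{proof}
The map $y\mapsto a_y\omega$ from $\Lambda^\vee$ to $\bw^{j-1}\Lambda$ is injective, and $\sum_i|a_i\omega|^2=j|\omega|^2$. As $\Lambda^\vee$ has co-volume $1$, the image has co-volume at most $(j|\omega|^2/r)^{r/2}$. Apply Theorem \ref{LatticeThm} to this image.
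\end{proof}

\section{The $\Theta$-series of a group of units}\label{Theta}
A \emph{weight} is a family $d=(d_v)_{v\in\AL}$ of positive numbers with sum $1$. It defines a norm on $\R^\AL$ by
\[
|x|_d^2:=\sum_vx_v^2/d_v\ \ge\ \|x\|_1^2.
\]
In this section we fix a weight $d$ and a sublattice $W\subset\LOG(\OLU)$ of rank $k\ge1$, with the norm $|\ |_d$. All estimates are uniform in $L$, $d$ and $W$.

\subsection{Positive definite functions}
Choose a subgroup $U\subset\OLU$ which $\LOG$ maps isomorphically onto $W$. For $u\in U$ and an embedding $\sigma\colon L\to\C$, write
\[
x:=\LOG(u),\qquad y_\sigma:=\log|\sigma u|,\qquad\chi_\sigma:=\sigma u/|\sigma u|,\qquad\zeta_\sigma:=\e^{-|y_\sigma|}\chi_\sigma.
\]
A function on $U$ is \emph{positive definite} if it is an integral of unitary characters against a finite positive measure. Such functions are closed under products, and they include $\chi_\sigma$ and $\zeta_\sigma$. For $s>0$ put
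\[
\rho(u):=\e^{-|x|_d^2/(2s^2)},\qquad\Theta:=(2\pi s^2)^{k/2}\e^{\deg W},\qquad\eta:=s\sqrt{k/(2\pi)}.
\]
For a linear form $\xi$ on $W_\R$, Poisson summation gives
\begin{equation}\label{Poisson}
\widehat\rho(\xi):=\sum_{u\in U}\rho(u)\e^{i\xi(x)}=\Theta\sum_{\xi'\in\xi+2\pi W^\vee}\e^{-s^2|\xi'|^2/2}\ge\Theta\,\e^{-s^2|\xi|^2/2}.
\end{equation}
Given a non-negative, positive definite function $f$ with $f(1)>0$, define
\[
Z:=\sum_{u\in U}\rho(u)f(u),\qquad\qquad\langle g\rangle:=\frac1Z\sum_{u\in U}\rho(u)f(u)g(u).
\]
By \eqref{Poisson}, $\langle g\rangle\ge0$ whenever $g$ is positive definite.

\begin{lemma}\label{Energy}
We have $\langle\|x\|_1\rangle\le2\eta$. For $0<t<1$,
\begin{equation}\label{EnergyIneq}
\sum_\sigma\big\langle-\log|1-t\zeta_\sigma|\big\rangle\le\eta+\frac n2\log\frac1t+\frac{nf(1)}Z\log\frac1{1-t},
\end{equation}
and each term on the left is at least $t\langle\zeta_\sigma\rangle\ge0$.
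\end{lemma}
\begin{proof}
As in \cite{RS}, formula \eqref{Poisson} and $\cosh\ge1$ give
\[
\tfrac12\big(\widehat\rho(\xi+\theta)+\widehat\rho(\xi-\theta)\big)\ge\e^{-s^2|\theta|^2/2}\,\widehat\rho(\xi).
\]
Hence $\langle\cos\theta(x)\rangle\ge\e^{-s^2|\theta|^2/2}$ for every linear form $\theta$. From $\pi|a|=\int_\R(1-\cos ta)\,t^{-2}\,dt$ we deduce that $\langle|\theta(x)|\rangle\le\sqrt{2/\pi}\,s|\theta|$. The forms $\theta_v(x):=x_v$ on $W_\R$ satisfy $\sum_v|\theta_v|^2/d_v=k$, so $\sum_v|\theta_v|\le\sqrt k$. This proves the first claim.

If $u\ne1$, then $1-u$ is a non-zero algebraic integer, so
\[
\sum_\sigma\log|1-\zeta_\sigma|=\log|\mathrm{Norm}_{L/\Q}(1-u)|-\tfrac12\|x\|_1\ge-\tfrac12\|x\|_1.
\]
Also $|1-t\zeta|^2-t|1-\zeta|^2=(1-t)(1-t|\zeta|^2)\ge0$ for $|\zeta|\le1$. This gives \eqref{EnergyIneq}, the last term coming from $u=1$. Finally, $\langle-\log|1-t\zeta_\sigma|\rangle=\sum_{m\ge1}t^m\langle\zeta_\sigma^m\rangle/m$, and every term of this series is non-negative.
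\end{proof}

\subsection{Co-volumes}
Let
\[
P(k):=-\frac k2\log\max\big\{5k,\sqrt{nk}\big\}.
\]
This is a concave function of the real variable $k>0$, and it tends to $0$ as $k\to0$.

\begin{lemma}\label{Covolume}
If $n$ is large enough, then $\deg W\le P(k)+\frac14\log n+4\log\log n$.
\end{lemma}

For large $k$ we concentrate $f$ at one place, following the clustering idea of Loher and Masser \cite{LM}. For intermediate $k$ we adapt the linear programming bound for codes \cite{MRRW}, in a form close to that of \cite{LL}.

\begin{proof}
\emph{Case $1$: $k\ge n/25$.} Suppose that $\deg W>P(k)$, and take $s^2:=2\pi k$. Then $\eta=k$ and $\Theta>(2\pi/\sqrt5)^k>\e^{1.03k}$. Fix an embedding $\sigma$, with place $v$, and define $\epsilon$ by $\epsilon^{e_v}=\e^{-1.02k}$. With $\phi(a):=\max\{0,1-|a|\}$, let
\[
f:=\phi(y_\sigma/\epsilon)\,\phi\big((\arg\chi_\sigma)/\epsilon\big),\qquad\qquad t:=1-\epsilon.
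\]
Both factors of $f$ are positive definite. The second remains so after subtracting the constant $\epsilon^{e_v-1}/(2\pi)$, by its Fourier series; if $v$ is real it equals $(1+\chi_\sigma)/2$. By \eqref{Poisson}, $\sum_u\rho(u)\phi(y_\sigma/\epsilon)$ is at least $\Theta$ times the mean of $\phi(y/\epsilon)$ for a centered Gaussian $y$ of variance at most $s^2$. Hence $Z\gg\Theta\epsilon^{e_v}/s>\e^{0.01k}/s$, and the right-hand side of \eqref{EnergyIneq} is $k+o(1)$.

On the support of $f$ we have $|1-t\zeta_\sigma|\le3\epsilon$, and likewise for $\bar\sigma$. So the left-hand side is at least $e_v\log(1/(3\epsilon))\ge1.02k-2\log3$, a contradiction.

\smallskip
\emph{Case $2$: $(\log n)^2\le k<n/25$.} Suppose again that $\deg W>P(k)$. Put $\alpha:=k/n$ and take $2\pi s^2:=\e\sqrt{nk}$. Then
\[
\Theta>\e^{k/2},\qquad\qquad3\eta=\frac{3\sqrt\e}{2\pi}\,n\alpha^{3/4}<0.79\,n\alpha^{3/4}.
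\]
The function $S:=\sum_\sigma\chi_\sigma$ is real. For $0\le m\le n/2$ we claim that
\begin{equation}\label{Words}
S^{m+2}-(m+1)(n-2m)S^m\quad\text{is positive definite.}
\end{equation}
Indeed, expand $S^m$ as a sum over words of length $m$ in the embeddings. Choose an embedding $\sigma$ whose place does not occur in a given word, and insert $\sigma$ at one position and $\bar\sigma$ at a later one. This can be done in at least $\binom{m+2}2(n-2m)$ ways, and it does not change the character. A word of length $m+2$ arises at most once for each place occurring in it exactly twice, hence at most $(m+2)/2$ times. This proves \eqref{Words}.

Now let
\[
q:=\lceil n\alpha^{3/2}/3\rceil,\qquad\lambda:=\sqrt{(2q+1)(n-4q)},\qquad f:=S^{2q}(S+\lambda)^2.
\]
For large $n$ we have $n-4q\ge0.98n$, and so $0.8\,n\alpha^{3/4}<\lambda\le n$. The function $f$ is non-negative and positive definite. By \eqref{Words},
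\[
(S-\lambda)f=(S^{2q+2}-\lambda^2S^{2q})(S+\lambda)
\]
is positive definite, whence $\langle S\rangle\ge\lambda$. Iterating \eqref{Words} shows that $f$ remains positive definite after subtracting $1\cdot3\cdots(2q+1)(0.98n)^{q+1}$. As $1\cdot3\cdots(2q+1)\ge(2(q+1)/\e)^{q+1}$ and $f(1)\le4n^{2q+2}$, we obtain
\[
\frac{f(1)}Z\le4\e^{-k/2}\Big(\frac{1.4\,n}{q+1}\Big)^{q+1}\le4\e^{-k/2}\big(4.2\,\alpha^{-3/2}\big)^{2+k\sqrt\alpha/3}\le n^{O(1)}\e^{-0.08k}.
\]
Here we used that $\frac13\sqrt\alpha\log(4.2\,\alpha^{-3/2})$ increases on $(0,\frac1{25}]$ to the value $\frac1{15}\log525<0.42$.

Take $t:=1-1/n$. The right-hand side of \eqref{EnergyIneq} is then $\eta+O(1)$. Since $\sum_\sigma|\zeta_\sigma-\chi_\sigma|\le\|x\|_1$, the left-hand side is at least $t(\lambda-2\eta)$. So $\lambda\le3\eta+O(1)$. This is impossible for large $n$, because $\lambda-3\eta>0.01\,n\alpha^{3/4}\ge0.01\,n^{1/4}$.

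\smallskip
\emph{Case $3$: $k<(\log n)^2$.} We have $\|\LOG(u)\|_1=2n\,\mathrm h(u)$, where $\mathrm h$ is the absolute logarithmic Weil height. Dobrowolski \cite{Do} proved that $\mathrm h(u)\gg n^{-1}(\log3n)^{-3}$ for non-torsion $u\in L^*$. Amoroso and David \cite{AD1} proved that $\mathrm h(u_1)\mathrm h(u_2)\gg n^{-1}(\log3n)^{-C}$ for multiplicatively independent $u_1,u_2\in L^*$, with $C$ absolute. So for large $n$ the first successive minimum of $W$ is at least $(\log n)^{-4}$, and the others are at least $n^{1/3}$. Minkowski's second theorem gives
\[
\mathrm{covol}(W)\ge k^{-k/2}n^{(k-1)/3}(\log n)^{-4}\ge(nk)^{k/4}n^{-1/4}(\log n)^{-4},
\]
since $n^{(k-1)/12}\ge k^{3k/4}$ in this range.
\end{proof}

\section{Proof of the Main Theorem}\label{Proof}
Let $j\ge2$ and $0\ne\omega\in\bw^j\LOG(\OLU)$. Let $\Lambda$ be the smallest saturated sublattice of $\LOG(\OLU)$ such that $\omega\in\bw^j\Lambda$, and let $r$ be its rank. Until the last paragraph we assume that $n$ is large. For a weight $d$, let $H_d$ be the operator $H_\Lambda$ for the norm $|\ |_d$, and let $\mu_1\ge\cdots\ge\mu_r$ be its eigenvalues. Since $P$ is concave and $P(1)=-\frac14\log n$, Lemma \ref{Covolume} gives
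\begin{equation}\label{Polygon}
\mu_1+\cdots+\mu_k\le P(k)-P(1)+4\log\log n\qquad\qquad(1\le k\le r).
\end{equation}
In particular,
\begin{equation}\label{TwoSlopes}
\e^{2\mu_1}\le(\log n)^8,\qquad\qquad\e^{2\mu_2}\le\e^{\mu_1+\mu_2}\le n^{-1/5}.
\end{equation}

We first prove \eqref{Main2}. Take all $d_v$ equal, so that $|\omega|_d=(r_L+1)^{j/2}\|\omega\|_2$. Theorem \ref{LatticeThm} and \eqref{Polygon} give
\[
\|\omega\|_2\ge n^{-1/4}(\log n)^{-4}\Big(\frac{10j}{\pi(r_L+1)}\Big)^{j/2}.
\]
If $j\ge\frac25r_L$, this exceeds $1.1^j$ for large $n$, because $4/\pi>1.1^2$ and $r_L+1\ge n/2$.

To prove \eqref{Main1} we choose the weight more carefully. Put $\epsilon:=1/\log n$ if $r\ge(\log n)^{20}$, and $\epsilon:=n^{-1/5}$ otherwise. Define
\[
\psi(\mu):=2\int_{-\infty}^\mu\min\{\e^{2t},\epsilon\}\,dt,\qquad\qquad Q_d:=\tfrac12\psi'(H_d).
\]
The function $\psi$ is convex and increasing. We extend $Q_d$ by $0$ on the orthogonal complement of $\Lambda_\R$ in $\R^\AL$ for the norm $|\ |_d$.

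\begin{lemma}\label{GoodWeight}
For every $\theta>0$ there is a weight $d$ such that
\begin{equation}\label{Domination}
\big|\big(\bw^jQ_d^{1/2}\big)\omega\big|_d^2\le(\tr Q_d+\theta)^j\,\|\omega\|_1^2.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{TwoSlopes}, $\tr\psi(H_d)$ is bounded. So $\tr\psi(H_d)+\theta|\AL|^{-1}\sum_v\log d_v$ attains its maximum at some weight $d$. Replace $d_v$ by $d_v(1+t_v)$, where $\sum_vd_vt_v=0$. To first order this replaces $\Lambda$ by $\Lambda(T)$, where $T$ is the compression of $\frac12\mathrm{diag}(t_v)$ to $\Lambda_\R$. Lemma \ref{HN}(c) gives $\sum_vt_v\big((Q_d)_{vv}+\theta|\AL|^{-1}\big)=0$ for all such $(t_v)$, whence
\[
(Q_d)_{vv}+\theta|\AL|^{-1}=(\tr Q_d+\theta)\,d_v\qquad\qquad(v\in\AL).
\]
Thus $|Q_d^{1/2}\delta^v|_d^2=(Q_d)_{vv}/d_v\le\tr Q_d+\theta$. Now expand $\omega$ in wedge products of the $\delta^v$, and use Hadamard's inequality and the triangle inequality.
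\end{proof}

By \eqref{TwoSlopes}, the operators $Q_d$ and $\e^{2H_d}$ on $\Lambda_\R$ differ in at most one eigenvalue, and there the ratio is at least $\epsilon(\log n)^{-8}$. Corollary \ref{FullSupport} applies to $\omega$ in the semistable lattice $\Lambda(-H_d)$. With $d$ as in Lemma \ref{GoodWeight}, we conclude that
\begin{equation}\label{Final}
\|\omega\|_1^2\ge\frac{\epsilon\sqrt r}{j(\log n)^8}\Big(\frac2{\pi(\tr Q_d+\theta)}\Big)^j.
\end{equation}

We distinguish two cases. If $r<(\log n)^{20}$, take $\theta:=r\epsilon$ and use $\tr Q_d\le r\epsilon$. Since $j\ge2$, inequality \eqref{Final} gives
\[
\|\omega\|_1^2\ge\frac{n^{(j-1)/5}}{j(\log n)^8(\pi r)^j}\ge\Big(\frac{n^{1/10}}{2\pi(\log n)^{24}}\Big)^j,
\]
which implies \eqref{Main1} for large $n$.

Now suppose that $r\ge(\log n)^{20}$. By \eqref{Polygon}, the partial sums of the $\mu_k$ are at most those of the decreasing sequence
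\[
4\log\log n,\quad P(2)-P(1),\quad P(3)-P(2),\quad\ldots.
\]
As $\psi$ is convex and increasing, with $\frac12\psi'(\mu)\le\psi(\mu)\le\e^{2\mu}$, it follows that
\[
\tr Q_d\le\sum_k\psi(\mu_k)\le\psi(4\log\log n)+\int_0^n\e^{2P'(t)}\,dt.
\]
The first term on the right is $(1+9\log\log n)/\log n$, which tends to $0$. The integral equals
\[
\int_0^{n/25}\frac{dt}{\sqrt{\e nt}}+\int_{n/25}^n\frac{dt}{5\e t}=\frac2{5\sqrt\e}+\frac{\log25}{5\e}<0.48.
\]
Taking $\theta:=0.01$, we have $\tr Q_d+\theta\le\frac12$ for large $n$. Then \eqref{Final} gives
\[
\|\omega\|_1^2\ge\frac{\log n}j\Big(\frac4\pi\Big)^j.
\]
As $4/\pi>1.1^2$, this proves \eqref{Main1} for all $n$ beyond an absolute constant $n_0$.

Finally, if $n<n_0$, Northcott's theorem bounds $\|\LOG(u)\|_2$ below by an absolute positive constant for all non-torsion units $u$. By Minkowski's theorem, the slopes of $\LOG(\OLU)$ are then bounded above. Since $j<n_0$, Theorem \ref{LatticeThm} gives $\|\omega\|_1\ge\|\omega\|_2\ge c_0\,1.1^j$ with an absolute $c_0>0$. \qed

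\end{document}
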